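\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb{R}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\Ga}{\Gamma}
\newcommand{\de}{\delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\ra}{\rightarrow}
\newcommand{\sk}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Auslander's conjecture for $G_2$]{Auslander's conjecture for affine
crystallographic groups with linear part in $G_2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
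We prove that an affine crystallographic group in dimension $7$ is virtually
solvable if its linear part is contained in the split group $G_2$. This answers a
question of Abels, Margulis and Soifer. More generally, we show that a properly
discontinuous affine group with Zariski dense linear part in $SO(n+1,n)$ is not
cocompact if the $(n-1)$-st singular value tends to infinity on it. For the proof we
turn the positivity of Margulis invariants into a vector field on a large sphere, and
compute its degree in two ways. As an application, $SO(4,3)$ is the only remaining
candidate for a strongly irreducible holonomy of a compact complete affine
$7$-manifold.
\end{abstract}

\maketitle

\section{Introduction}

The existence problem for left-symmetric and Novikov structures on Lie algebras, as
studied by Burde and Dekimpe \cite{BD}, comes from a geometric question: which groups
are fundamental groups of compact complete affine manifolds? There are two parts to
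it. Milnor \cite{MIL} asked whether all torsion-free virtually polycyclic groups occur,
and Benoist \cite{BEN} showed that they do not. In the other direction one expects that
no further groups occur. This is Auslander's conjecture \cite{AUS}: every affine
crystallographic group is virtually solvable. Its left-invariant counterpart says that
the Lie algebra of a complete left-symmetric algebra is solvable, and is a theorem. For
discrete groups the conjecture has been open since 1964. Wherever it holds, the manifold
is finitely covered by a solvmanifold with a left-invariant affine structure \cite{FG},
and so it is described by a left-symmetric algebra. \par
The conjecture was proved in dimension at most $3$ by Fried and Goldman \cite{FG}, at
most $5$ by Tomanov \cite{TOM}, and at most $6$ by Abels, Margulis and Soifer
\cite{AMS2}. It also holds if the linear part lies in a Lorentz group \cite{GK}, in a
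reductive group of real rank one \cite{GM}, or in a group all of whose simple factors
have real rank at most one \cite{TOM}. Properness alone is not sufficient: Margulis
\cite{MAR} found free groups acting properly on $\R^3$. In dimension $7$ there are such
groups whose linear part is Zariski dense in $SO(4,3)$, or in its subgroup $G_2$ of real
rank two, see \cite{AMS1}, \cite{SMI}. Abels, Margulis and Soifer \cite{AMS2} ask, for
each of these two groups, whether such an action can be cocompact. \par
We answer the question for $G_2$, and obtain Auslander's conjecture for all groups with
linear part in $G_2$ (Theorem \ref{g2}). The main step works in every odd dimension. It
excludes a Zariski dense linear part in $SO(n+1,n)$ whenever the $(n-1)$-st singular
value tends to infinity (Theorem \ref{main}). No growth rate is required, and the $n$-th
singular value may stay bounded along a sequence. In particular the group need not be
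word hyperbolic or Anosov; for Anosov holonomy see \cite{CT}. We do not settle the
question for $SO(4,3)$ completely, see Remark \ref{open}. \par
The paper is organized as follows: in Section 2 we recall the Margulis invariant and
prove a lemma on $2\times 2$ matrices. In Section 3 we compactify a properly
discontinuous group by linear relations and show that its displacement is positive at
infinity. In Section 4 we construct a vector field from this and prove the main step. In
the last section we reduce the case of $G_2$ to it.

\section{Crystallographic groups and Margulis invariants}

For an affine transformation $\ga$ we denote its linear part by $\ell(\ga)$.

\begin{defi}
A group $\Ga$ of affine transformations of a real vector space $V$ is {\it properly
discontinuous}, if for each compact $D\subset V$ there are only finitely many
$\ga\in\Ga$ with $\ga D\cap D\neq\emptyset$. It is {\it crystallographic}, if in addition
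$\Ga\backslash V$ is compact.
\end{defi}

Let $n\ge 3$ be odd, and let $V=\R^{2n+1}$ carry a symmetric bilinear form
$\sk{\,}{\,}$ of signature $(n+1,n)$. Put $q(v)=\sk vv$. Let $H$ be the identity
component of $SO(n+1,n)$, or let $n=3$ and let $H$ be the identity component of the split
group $G_2\subset SO(4,3)$. Fix an orthogonal decomposition $V=P\oplus N$ into a positive
and a negative definite subspace, such that the involution $\theta=1_P\oplus(-1_N)$
normalizes $H$. Then $(v,w)=\sk{v}{\theta w}$ is a Euclidean scalar product. We write
$|v|$ for its norm, and $v_P,v_N$ for the components of $v$. The logarithms of the
singular values of $g\in H$ are $0$ and $\pm\mu_i(g)$, where
$\mu_1(g)\ge\dots\ge\mu_n(g)\ge 0$.

We need the following standard facts on $H$. There is a Cartan decomposition
$H=H_c\exp(\mathfrak a^+)H_c$, where $H_c$ is the group of Euclidean isometries in $H$ and
$\mathfrak a^+$ is a closed Weyl chamber. The space $V$ has an orthonormal basis of weight
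vectors $v_\be$ with distinct weights $0,\pm\be_1,\dots,\pm\be_n$. Here
$\be_1\ge\dots\ge\be_n\ge0$ on $\mathfrak a^+$, and $\be_n>0$ in its interior. Each weight
$\be\neq 0$ is a root, and has a root vector $e_\be$ with $e_\be v_0=v_\be$. The spans
$V_+$ and $V_-$ of the positive and the negative weight vectors are maximal isotropic
and $H$-conjugate. For $G_2$ we have $\be_1=\be_2+\be_3$.

A maximal isotropic subspace $E$ is the graph of an isometric embedding of $(N,-q)$ into
$P$. Fixed orientations of $N$ and $P$ therefore determine a unit vector $\ep(E)$ in the
positive definite line $E^\perp/E$. It depends continuously on $E$, and hence is
$H$-equivariant. Note that every isotropic vector of $E^\perp$ lies in $E$.

\begin{defi}
For maximal isotropic subspaces with $E\cap F=0$, let $\nu(E,F)$ be the vector in
$E^\perp\cap F^\perp$ which represents $\ep(E)$.
\end{defi}

We have $\nu(F,E)=(-1)^n\nu(E,F)=-\nu(E,F)$. Indeed, the pairs $(E,F)$ form a connected
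set, so that it suffices to check this for $F=\theta E$, where it is clear.

{\it Until the end of Section 4 we assume that $\Ga\subset H\ltimes V$ is properly
discontinuous, and that $\ell(\Ga)$ is Zariski dense in $H$.} By \cite{BL}, \cite{PRA}
there is an $a_0\in\Ga$ whose linear part is loxodromic. Let $a$ be a conjugate of $a_0$ in
$\Ga$. The expanding and contracting subspaces $E_a$, $E_a^-$ of $\ell(a)$ are
$H$-conjugate to $V_+$, and $\ell(a)$ fixes $\nu_a=\nu(E_a,E_a^-)$. There is a point $o_a$
with
\[
a(o_a)=o_a+\al\nu_a .
\]
The number $\al$ is the {\it Margulis invariant}, and is the same for all conjugates. It
is non-zero, since $a$ has infinite order and so has no fixed point. After reversing the
orientation of $P$ if necessary, we have $\al>0$. Put
\[
\La=\{E_a\}=\ell(\Ga)E_{a_0},\qquad \mathcal A_a=o_a+E_a^\perp,\qquad
t_a(p)=\sk{p-o_a}{\nu_a}.
\]
A point of $\mathcal A_a$ has the form $p=o_a+t_a(p)\nu_a+e$ with $e\in E_a$, and
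\begin{equation}\label{contract}
a^{-k}(p)=o_a+(t_a(p)-k\al)\nu_a+\ell(a)^{-k}e .
\end{equation}
Here the norm of $\ell(a)^{-k}$ on $E_a$ decays exponentially in $k$.

The next lemma concerns a space $L$ of signature $(2,1)$. Given a continuous choice of
unit vectors $\ep(e)\in e^\perp/e$ for the isotropic lines $e\subset L$, we define
$\nu(e,f)$ for $e\ne f$ as above.

\begin{lem}\label{plane}
Let $u\in L$, and let $e_i\neq f_i$ be finitely many pairs of isotropic lines. Assume that
$\sk{\nu(e_i,f_i)}{u}>0$ for all $i$, and that $\sk{\nu(e_i,f_l)}{u}\ge0$ whenever
$e_i\neq f_l$. Then every convex combination $x$ of the vectors $\nu(e_i,f_i)$ satisfies
$x\neq0$ and $q(x)\ge 0$.
\end{lem}

\begin{proof}
Clearly $\sk xu>0$, so that $x\ne0$. Identify $L$ with $\mathfrak{sl}_2(\R)$, with the form
$\frac12\tr(xy)$. Isotropic lines correspond to lines in $\R^2$, by taking kernels. Let
$s_i,s_i'\in\R^2$ span the lines belonging to $e_i,f_i$. With the determinant form $\om$ put
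\[
c_{il}=\om(s_i,s'_l),\qquad b_{il}=\om(us_i,s_l'),
\]
and normalize the vectors so that $c_{ii}=1$. After multiplying the identification by $-1$
if necessary, we have $\nu(e_i,f_l)=2\Pi_{il}-1$, where $\Pi_{il}$ is the projection onto
$s_i$ along $s'_l$. Hence $\sk{\nu(e_i,f_l)}u=b_{il}/c_{il}$. The assumptions say that
$b_{ii}>0$ and $b_{il}c_{il}\ge0$.

The numbers $b_{il}$ and $c_{il}$ are not both zero. Otherwise $s_i$ and $s'_l$ would span
the same eigenline of $u$, with eigenvalue $\kappa$ say, and we would have $b_{ii}=\kappa$
and $b_{ll}=-\kappa$. Let $\sigma_{il}=\pm1$ be the sign of $b_{il}+c_{il}$. By the
Pl\"ucker relation, $c_{ij}c_{jl}-c_{il}c_{jj}$ does not change if we apply $\exp(tu)$ to
$s_i$ and $s_j$. Differentiating at $t=0$ we obtain
\[
b_{ij}c_{jl}+c_{ij}b_{jl}=b_{il}+c_{il}b_{jj}.
\]
The right hand side is non-zero and has sign $\sigma_{il}$. It follows that
$\sigma_{il}=\sigma_{ij}\sigma_{jl}$. Thus all cyclic products
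$c_{i_1i_2}c_{i_2i_3}\cdots c_{i_ki_1}$ are non-negative.

Now $x=2Q-1$, where $Q$ is a convex combination of the $\Pi_{ii}$. The trace of a product of
these projections is such a cyclic product. Hence $\tr Q^k\ge0$ for all $k\ge1$, which is
impossible for a real $2\times2$ matrix with non-real eigenvalues. So $x$ has real
eigenvalues, i.e., $q(x)\ge0$.
\end{proof}

\section{Positivity at infinity via linear relations}

We compactify $H$ by limits of graphs, as in \cite{NER}, and keep track of the translation
part by a linear form. Equip $W=V\oplus V$ with its Euclidean norm and with the bilinear form
\[
[(v',v),(w',w)]=\sk vw-\sk{v'}{w'} .
\]
The graph $R_g=\{(v',gv')\}$ of $g\in H$ is its own orthogonal space for this form. So is
every element of the closure $\mathcal R$ of these graphs in the Grassmannian.

Let $\ga\in H\ltimes V$ and $g=\ell(\ga)$. If $\ga(p')=p$, then
\begin{equation}\label{form}
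\sk{v}{\ga(0)}=\sk vp-\sk{v'}{p'}\qquad\text{for all }(v',v)\in R_g .
\end{equation}
Let $\rho(\ga)$ be the norm of this linear form on $R_g$. By \eqref{form} it equals the
distance from the origin of $W$ to the affine graph of $\ga$. Since $\Ga$ is properly
discontinuous, $\rho(\ga)\ra\infty$ as $\ga$ leaves the finite subsets of $\Ga$. For
$\rho(\ga)>0$ let $\la_\ga$ be the form \eqref{form} divided by $\rho(\ga)$.

\begin{defi}
The pairs $(R,\la)$, where $R\in\mathcal R$ and $\la\in R^*$ has norm one, form a compact
space. A {\it boundary pair} is a limit of pairs $(R_{\ell(\ga_m)},\la_{\ga_m})$ with
distinct $\ga_m\in\Ga$. A pair $(E,F)$ of maximal isotropic subspaces of $V$ is
{\it transversal} to $R$, if $R\cap(E\times F)=0$.
\end{defi}

Taking orthogonal spaces we see that
\begin{equation}\label{dim}
\dim R\cap(E^\perp\times F^\perp)=1+\dim R\cap(E\times F).
\end{equation}
For a transversal pair we thus have $R+(E^\perp\times F^\perp)=W$, and the intersection is a
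line. A non-zero vector $(v',v)$ on this line satisfies $q(v')=q(v)>0$, since otherwise it
would lie in $E\times F$. Let
\[
\zeta_R(E,F)=(v',v)
\]
be the vector on the line for which $v'$ represents $\ep(E)$. It depends continuously on
$(R,E,F)$. For $R=R_g$ we have $v=\nu(gE,F)$, so that $v$ represents $-\ep(F)$. By
continuity the last statement holds for all $R\in\mathcal R$.

\begin{lem}\label{span}
For every $R\in\mathcal R$ and $0\ne\la\in R^*$ there is a pair $(E,F)\in\La\times\La$ which
is transversal to $R$ and satisfies $\la(\zeta_R(E,F))\neq0$.
\end{lem}

\begin{proof}
By \eqref{dim} the two conditions together mean that
$\ker\la\cap(E^\perp\times F^\perp)=0$. For $E=h'V_+$ and $F=hV_+$ this is a Zariski open
condition on $(h',h)\in H\times H$. As $\ell(\Ga)$ is Zariski dense, it suffices to show that
the vectors $\zeta_R(E,F)$ with $E,F\in HV_+$ span $R$. Let $R_1$ be their span. It is
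invariant under the stabilizer of $R$ in $H\times H$.

By the Cartan decomposition we may assume that $R=\lim R_{\exp\xi_m}$ with
$\xi_m\in\mathfrak a^+$. We may also assume that for each weight $\be$ the unit vector in the
direction of $(1,e^{\be(\xi_m)})\in\R^2$ has a limit $(s'_\be,s_\be)$. Then
\begin{equation}\label{normal}
R=\bigoplus_\be\R\,(s'_\be v_\be,\,s_\be v_\be).
\end{equation}
We have $s_\be\ne0$ for positive $\be$ and $s'_\be\ne0$ for negative $\be$. Hence $(V_+,V_-)$
is transversal to $R$, and $(v_0,v_0)\in R_1$. The graph $R_g$ is invariant under
$(h,ghg^{-1})$ for all $h\in H$. In the limit it follows that $R$ is invariant under
$(\exp ts'_\be e_\be,\exp ts_\be e_\be)$ for $\be\neq0$ and $t\in\R$. Applying this to
$(v_0,v_0)$ and differentiating gives $(s'_\be v_\be,s_\be v_\be)\in R_1$.
\end{proof}

The following is a version at infinity of the opposite sign lemma of \cite{MAR},
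\cite{AMS1}. The idea of its proof, to intersect two invariant affine subspaces and to pull
back, is taken from there.

\begin{prop}\label{positive}
Let $(R,\la)$ be a boundary pair, and let $(E,F)\in\La\times\La$ be transversal to $R$. Then
$\la(\zeta_R(E,F))\ge0$.
\end{prop}

\begin{proof}
Suppose that $\la(\zeta_R(E,F))=-c<0$. Let $\ga_m$ be a sequence defining $(R,\la)$, and put
$g_m=\ell(\ga_m)$ and $\rho_m=\rho(\ga_m)$. Write $E=E_a$ and $F=E_b$ with conjugates $a,b$
of $a_0$. For large $m$ the vectors $\zeta_m=\zeta_{R_{g_m}}(E,F)$ are defined, and they
converge to $\zeta_R(E,F)$.

The affine graph of $\ga_m$ contains a point of norm $\rho_m$, and
$R+(E^\perp\times F^\perp)=W$. Hence this graph meets $\mathcal A_a\times\mathcal A_b$ in a
line parallel to $\zeta_m$, which contains a point of norm $O(\rho_m)$. The components of
$\zeta_m$ are bounded and represent $\ep(E)$ and $-\ep(F)$. So for all $(p',p)$ on the line
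\eqref{form} gives
\[
t_a(p')+t_b(p)=-\rho_m\la_{\ga_m}(\zeta_m)+O(1)=(c+o(1))\rho_m .
\]
Moving by $s\zeta_m$ increases $t_a$ by $s$ and decreases $t_b$ by $s$. We therefore find a
point $(p'_m,p_m)$ on the line, of norm $O(\rho_m)$, with
\[
t_a(p_m')=t_b(p_m)=t_m=(c/2+o(1))\rho_m .
\]
Let $k_m=\lfloor t_m/\al\rfloor$. By \eqref{contract} the sequences $a^{-k_m}(p'_m)$ and
$b^{-k_m}(p_m)$ are bounded. The element $b^{-k_m}\ga_ma^{k_m}\in\Ga$ maps the first to the
second. By proper discontinuity it is equal to a fixed $\de$ along a subsequence. For
$0\neq z\in E$ we then have
\[
\bigl(\ell(a)^{k_m}z,\;\ell(b)^{k_m}\ell(\de)z\bigr)\in R_{g_m}.
\]
The first component lies in $E$ and tends to infinity. The second stays at bounded distance
from $F$. After normalizing we obtain a non-zero vector in $R\cap(E\times F)$ in the limit.
This contradicts transversality.
\end{proof}

\begin{cor}\label{choice}
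There are finitely many pairs $(E_i,F_i)\in\La\times\La$, and compact sets $\mathcal K_i$ of
pairs $(R,\la)$, with the following properties.
\begin{itemize}
\item[(1)] For $(R,\la)\in\mathcal K_i$ the pair $(E_i,F_i)$ is transversal to $R$, and
$\la(\zeta_R(E_i,F_i))>0$.
\item[(2)] For all but finitely many $\ga\in\Ga$ there is an index $i(\ga)$ with
$(R_{\ell(\ga)},\la_\ga)\in\mathcal K_{i(\ga)}$.
\end{itemize}
\end{cor}

\begin{proof}
The conditions in (1) are open. By Lemma \ref{span} and Proposition \ref{positive} each
boundary pair satisfies them for some pair in $\La\times\La$. Cover the compact set of
boundary pairs by the interiors of finitely many suitable compact neighborhoods.
\end{proof}

Finally we describe the limit $R$ of a sequence $R_{g_m}$ in more detail. Put
\[
U=\{v\mid(0,v)\in R\},\qquad U'=\{v'\mid(v',0)\in R\}.
\]
By \eqref{normal} these are isotropic subspaces, whose dimension is the number of $i$ with
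$\mu_i(g_m)\ra\infty$. The second projection identifies $R/(U'\times U)$ with $U^\perp/U$.

\begin{lem}\label{limit}
Let $E,F$ be maximal isotropic with $E\cap U'=0$. Then $g_mE$ converges to a maximal
isotropic subspace $R(E)$ containing $U$. The pair $(E,F)$ is transversal to $R$ if and only
if $R(E)\cap F=0$. In that case the second component of $\zeta_R(E,F)$ is $\nu(R(E),F)$.
\end{lem}

\begin{proof}
The orthogonal space of $R+(E\times V)$ is $(U'\cap E^\perp)\times0=0$. Hence
$R_{g_m}\cap(E\times V)$ converges to $R\cap(E\times V)$. The second projection is injective
on this limit. Its image $R(E)$ is therefore the limit of $g_mE$, and it contains $U$. The
criterion for transversality follows from the injectivity, and the last claim from
continuity.
\end{proof}

\section{Construction of a vector field and its degree}

In this section we prove the following result.

\begin{thm}\label{main}
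Let $\Ga\subset H\ltimes V$ be properly discontinuous with Zariski dense linear part. Suppose
that $\mu_{n-1}(\ell(\ga))\ra\infty$ as $\ga$ leaves the finite subsets of $\Ga$. Then $\Ga$
is not crystallographic.
\end{thm}

Assume to the contrary that $\Ga\backslash V$ is compact. Choose a continuous function
$\psi\ge0$ on $V$, with compact support $D$, such that $\sum_\ga\psi(\ga^{-1}y)=1$ for all
$y$. With $i=i(\ga)$ as in Corollary \ref{choice} put $X_\ga=\nu(\ell(\ga)E_i,F_i)$, and for
large $|y|$ define
\[
X(y)=\sum_{\ga\in\Ga}\psi(\ga^{-1}y)X_\ga .
\]
By compactness of the $\mathcal K_i$, the vectors $X_\ga$ and $\ell(\ga)^{-1}X_\ga$ are
bounded, and $\sk{X_\ga}{\ga(0)}\ge c\rho(\ga)$ with a constant $c>0$. For $y\in\ga D$,
formula \eqref{form} gives $\sk{X_\ga}y\ge c\rho(\ga)-O(1)$. Hence
\begin{equation}\label{outward}
\sk{X(y)}y>0\qquad\text{for all large }|y| .
\end{equation}
So on a large sphere $X/|X|$ is homotopic to $\theta y/|y|$, and has degree $\pm1$. We will
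show that its degree is zero.

In the symmetric space $H/H_c$ take the barycenter of the points $\ell(\ga)H_c$ with weights
$\psi(\ga^{-1}y)$. Write it as $g(y)H_c$ with a symmetric positive definite $g(y)\in H$. Then
$g(y)$ is continuous in $y$, and $g(y)^{-1}\ell(\ga)$ stays in a compact set for
$y\in\ga D$. Put $\mu_i(y)=\mu_i(g(y))$. By assumption $\mu_{n-1}(y)\ra\infty$ as
$|y|\ra\infty$. Define a Euclidean norm by
\[
\|v\|_y^2=|v|^2+|g(y)^{-1}v|^2 .
\]
It is the norm of the vector in $R_{g(y)}$ with second component $v$. There is a constant $C$
with $\|X(y)\|_y\le C$ for all large $|y|$. Let $\rho(y)$ be the norm of the linear form
$\sk{\cdot}{y}$ with respect to $\|\cdot\|_y$. Let $Z(y)$ be the vector with $\|Z(y)\|_y=1$
and $\sk{Z(y)}y=\rho(y)$.

If $\mu_{n-1}(y)>\mu_n(y)$, then we have a decomposition, continuous in $y$,
\[
V=U(y)\oplus L(y)\oplus\theta U(y).
\]
Here $U(y)$ belongs to the $n-1$ largest eigenvalues of $g(y)$, and $L(y)$ to the three middle
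ones. The decomposition is orthogonal for both Euclidean norms. The space $L(y)$ is
$\theta$-invariant and has signature $(2,1)$. We write $v=v_++v_L+v_-$ for the components of a
vector $v$. Then
\begin{equation}\label{norms}
\|v_+\|_y\le 2|v_+|,\qquad \|v_L\|_y\le(1+e^{\mu_n(y)})|v_L|,\qquad
|v_-|\le e^{-\mu_{n-1}(y)}\|v\|_y .
\end{equation}
Put $T(y)=Z(y)_++Z(y)_-$ and $\tau(y)=\|T(y)\|_y$. Thus $\tau(y)$ is the norm of the
restriction of $\sk{\cdot}y/\rho(y)$ to $U(y)\oplus\theta U(y)$, and
\begin{equation}\label{tau}
\sk{T(y)}y=\rho(y)\tau(y)^2 .
\end{equation}

\begin{lem}\label{sequence}
Let $|y_m|\ra\infty$.
\begin{itemize}
\item[(1)] If $\mu_n(y_m)\ra\infty$, then $q(X(y_m))\ra1$.
\item[(2)] If $\mu_n(y_m)$ is bounded and $\tau(y_m)\ra0$, then $X(y_m)_L\notin N$ for all
large $m$.
\end{itemize}
\end{lem}

\begin{proof}
We may pass to subsequences throughout. Choose $\ga_m$ with $y_m\in\ga_mD$, and assume that
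these elements define a boundary pair $(R,\la)$. Every $\ga$ with $y_m\in\ga D$ has the form
$\ga_m\de$, where $\de$ lies in a fixed finite set. We may assume that $i=i(\ga_m\de)$ depends
only on $\de$. Put $E_\de=\ell(\de)E_i\in\La$ and $F_\de=F_i$.

The map $\ell(\de)^{-1}\times1$ takes $R_{\ell(\ga_m)}$ to $R_{\ell(\ga_m\de)}$. Under it the
forms \eqref{form} of $\ga_m$ and $\ga_m\de$ differ by a bounded form. Since
$\rho(\ga_m)\ra\infty$, their normalizations agree in the limit up to a positive factor.
Corollary \ref{choice} now shows that $(E_\de,F_\de)$ is transversal to $R$, and that
$\la(\zeta_R(E_\de,F_\de))>0$. In particular $E_\de\cap U'=0$ and $F_\de\cap U=0$. By Lemma
\ref{limit} we may assume that $X(y_m)$ converges to a convex combination $x$ of the vectors
$\nu(R(E_\de),F_\de)$.

In case (1) the space $U$ is maximal isotropic, so that $R(E_\de)=U$ for all $\de$. Then $x$
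represents $\ep(U)$, and $q(x)=1$.

In case (2) we have $\dim U=n-1$. We may assume that $g(y_m)^{-1}\ell(\ga_m)$ converges to
some $h\in H$. Then $h\times1$ takes $R$ to $\lim R_{g(y_m)}$. As before, it takes $\la$ to a
positive multiple of the limit of the forms $\sk{\cdot}{y_m}/\rho(y_m)$. The part of
$R_{g(y_m)}$ lying over $U(y_m)\oplus\theta U(y_m)$ converges to $hU'\times U$, and $U(y_m)$
converges to $U$. Hence $\tau(y_m)\ra0$ implies that $\la$ vanishes on $U'\times U$. So there
is a vector $u$ in $\bar L=U^\perp/U$ with
\[
\la(v',v)=\sk{\bar v}u ,
\]
where $\bar v$ denotes the class of $v$.

The space $\bar L$ has signature $(2,1)$. Let $e_\de=R(E_\de)/U$, and let $f_\de$ be the image
of the line $F_\de\cap U^\perp$ in $\bar L$. These are isotropic lines. We have
$R(E_\de)\cap F_{\de'}=0$ if and only if $e_\de\neq f_{\de'}$. In that case
$\nu(R(E_\de),F_{\de'})$ has the class $\nu(e_\de,f_{\de'})$, for the orientations induced by
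$\ep$. By Lemma \ref{limit} and Proposition \ref{positive}, applied to all such pairs
$(E_\de,F_{\de'})$, the assumptions of Lemma \ref{plane} are satisfied. Hence $\bar x\ne0$ and
$q(\bar x)\ge0$. Now $X(y_m)_L$ converges to a representative of $\bar x$. This representative
is not in the closed subspace $N$, and the claim follows.
\end{proof}

\begin{cor}\label{constants}
There are $M,\eta>0$ such that for all large $|y|$ the following holds.
\begin{itemize}
\item[(1)] If $\mu_n(y)\ge M$, then $q(X(y))\ge\frac12$.
\item[(2)] If $M\le\mu_n(y)\le M+1$, or if $\mu_n(y)\le M+1$ and $\tau(y)\le\eta$, then
$X(y)_L\notin N$.
\end{itemize}
\end{cor}

\begin{proof}
The first part of Lemma \ref{sequence} gives $M$, and then the second part gives $\eta$. For
$M\le\mu_n(y)\le M+1$ we obtain from \eqref{norms}
\[
q(X_L)=q(X)-2\sk{X_+}{X_-}\ge\tfrac12-2C^2e^{-\mu_{n-1}(y)}>0 . \qedhere
\]
\end{proof}

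It remains to treat the points where $\mu_n$ is bounded and $\tau$ is not small. There $X$ may
well meet $N$, and we use that the sphere has even dimension.

\begin{proof}[Proof of Theorem \ref{main}]
Put $A=C+1$, and choose $B$ so large that
\begin{equation}\label{AB}
B\eta^2/4\ge A(1+e^{M+1}),\qquad 2(C+1)/B<\eta .
\end{equation}
Let $S=\{|y|=r\}$, where $r$ is so large that \eqref{outward} and Corollary \ref{constants}
hold on $S$, and that on $S$
\begin{equation}\label{r}
\mu_{n-1}>M+1,\qquad (C+B)e^{-\mu_{n-1}}\le1 .
\end{equation}
Consider the open set $\Om$ and its compact subset $\Om_0$ given by
\[
\Om=\{y\in S\mid\mu_n<M+1,\ \tau>\eta/2\},\qquad
\Om_0=\{y\in S\mid\mu_n\le M,\ \tau\ge\eta\}.
\]
Since $L(y)$ and its complement are $\theta$-invariant, $v\in N$ implies $v_L\in N$. By
Corollary \ref{constants} we have $X\notin N$ on $S\setminus\Om_0$, and $X_L\notin N$ on
$\Om\setminus\Om_0$. As $L(y)\cap N$ is a line, the space
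\[
\tilde\Om=\{(y,w)\mid y\in\Om,\ w\in L(y)\cap N,\ |w|=1\}
\]
is a double cover of $\Om$. We orient it by the projection, and regard functions on $\Om$ as
functions on $\tilde\Om$.

Let $f\colon\tilde\Om\ra V\setminus0$ be continuous with $f^{-1}(N)$ compact. Denote by $d(f)$
the local degree of $f/|f|$ over a unit vector of $N$, see \cite[Chapter VIII]{DOL}. It does
not depend on this vector, because the unit sphere of $N$ is connected. It is invariant under
homotopies for which the preimage of $N$ is compact. The antipodal map of $S^{2n}$ has degree
$-1$, so that $d(-f)=-d(f)$. Since $X^{-1}(N)\cap S\subset\Om_0$, we have
\[
d(X)=\pm2 .
\]

Let $\chi\colon\Om\ra[0,1]$ be continuous, with compact support and equal to $1$ on $\Om_0$.
For $0\le s\le1$ put
\[
f_s(y,w)=X(y)+s\chi(y)\bigl(Aw+BT(y)\bigr).
\]
By \eqref{norms}, \eqref{tau} and \eqref{AB} we have $\sk{Aw+BT(y)}y\ge0$. So $f_s$ has no
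zeros by \eqref{outward}. Outside the support of $\chi$ we have $f_s=X\notin N$. Hence $f=f_1$
satisfies $d(f)=\pm2$.

Define a continuous map $v\colon\tilde\Om\ra N$ by $v=Z_--\theta Z_-$. We claim that $f$ and
$v$ are linearly independent at every point where $f\in N$. At such a point
$f_L=X_L+\chi Aw\in N$, so that $X_L\in N$. Hence $y\in\Om_0$ and $\chi=1$. It follows that
$|f_L|\ge A-C=1$. The equation $\theta f=-f$ gives $|f_+|=|f_-|$, and $|f_-|\le1$ by
\eqref{norms} and \eqref{r}. Since $f_+=X_++BZ_+$, we obtain
\[
\|Z_+\|_y\le2|Z_+|\le2(C+1)/B<\eta\le\tau(y).
\]
Thus $Z_-\neq0$, and so $v\ne0$. As $v_L=0$ and $f_L\neq0$, the claim follows.

The space $P$ has even dimension $n+1$. Choose an orthogonal complex structure $J$ on it, and
put
\[
Y=Jf_P+|f_N|^2v-(f_N,v)f_N .
\]
Then $(Y,f)=0$. The map $Y$ has no zeros: this is clear where $f_P\neq0$, and follows from the
claim where $f_P=0$. Therefore
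\[
(\cos t)f+(\sin t)Y,\qquad 0\le t\le\pi,
\]
is a homotopy from $f$ to $-f$ in $V\setminus0$. Its $P$-component has norm $|f_P|$ for all
$t$, so the preimage of $N$ does not change. We conclude that $d(f)=d(-f)=-d(f)$. This
contradicts $d(f)=\pm2$.
\end{proof}

For even $n$ no properly discontinuous group has Zariski dense linear part in $SO(n+1,n)$, by
\cite{AMS1}. For odd $n$ we may pass to a subgroup of finite index with linear part in $H$.
Hence we obtain:

\begin{cor}\label{orth}
Let $n\ge2$. If a crystallographic group has Zariski dense linear part in $SO(n+1,n)$, then
$\mu_{n-1}\circ\ell$ is bounded on an infinite subset of it.
\end{cor}

\section{A reduction to the case of Zariski dense linear part}

We now apply Theorem \ref{main} to $G_2$, where its hypothesis on singular values turns out to
be automatic. Two known results are needed.

\begin{itemize}
\item[(a)] If all simple factors of a Levi subgroup of the Zariski closure of a
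crystallographic group have real rank at most one, then the group is virtually solvable
\cite{TOM}.
\item[(b)] If $\Ga$ is a discrete group of affine transformations, then the identity component
of the closure of $\ell(\Ga)$ is solvable. This is due to Auslander, see
\cite[Theorem 8.24]{RAG}.
\end{itemize}

A crystallographic group is finitely generated. By Selberg's lemma it has a torsion-free
subgroup of finite index, and such a subgroup acts freely.

\begin{prop}\label{dense}
No crystallographic group in dimension $7$ has Zariski dense linear part in the split group
$G_2$.
\end{prop}

\begin{proof}
Let $\Ga$ be such a group. We may assume that $\ell(\Ga)\subset H$. The translations in $\Ga$
span an $H$-invariant subspace, which is $0$ or $V$. In the second case they would act
cocompactly and so have finite index in $\Ga$, which is impossible. Hence $\ell$ is injective
on $\Ga$.

The Lie algebra of the closure of $\ell(\Ga)$ is solvable by (b). It is an ideal of the simple
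Lie algebra of $H$ by Zariski density, and hence is zero. So $\ell(\Ga)$ is discrete, and
$\mu_1\circ\ell$ tends to infinity on $\Ga$. On $G_2$ we have $\mu_1=\mu_2+\mu_3\le2\mu_2$.
Therefore $\mu_2\circ\ell$ tends to infinity as well, contradicting Theorem \ref{main} for
$n=3$.
\end{proof}

\begin{thm}\label{g2}
Every crystallographic subgroup of $G_2\ltimes\R^7$ is virtually solvable.
\end{thm}

\begin{proof}
Let $\Ga$ be such a group. We may assume that it is torsion-free, and that the Zariski closure
$G$ of $\ell(\Ga)$ is Zariski connected. By (a) we may also assume that the Lie algebra
$\mathfrak g$ of $G$ contains a simple subalgebra of real rank two. Such a subalgebra of the
split algebra $\mathfrak g_2$ is either $\mathfrak g_2$ itself or the maximal subalgebra
$\mathfrak{sl}_3(\R)$. The case $\mathfrak g=\mathfrak g_2$ is excluded by Proposition
\ref{dense}.

Hence $G=SL_3(\R)$ and $V=\R^3\oplus(\R^3)^*\oplus\R$. The translation component in the trivial
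summand is a homomorphism $\Ga\ra\R$, and so vanishes on $[\Ga,\Ga]$. The linear part of
$[\Ga,\Ga]$ is still Zariski dense in $G$. So this subgroup contains an element which has no
eigenvalue $1$ on $\R^3\oplus(\R^3)^*$. This element is non-trivial and has a fixed point, a
contradiction.
\end{proof}

By \cite{FG} a virtually solvable crystallographic group is virtually a lattice in a simply
transitive group of affine transformations. This gives the following geometric statement. For
the compact form of $G_2$ it follows from Bieberbach's theorem.

\begin{cor}
A compact complete affine $7$-manifold with a parallel split $G_2$-structure is finitely
covered by a quotient of a solvable Lie group with a complete left-invariant affine structure.
\end{cor}

A linear group is called {\it strongly irreducible}, if all its subgroups of finite index are
irreducible.

\begin{cor}
Let $\Ga$ be a crystallographic group in dimension $7$ with strongly irreducible linear part.
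Then the Zariski closure of $\ell(\Ga)$ has identity component $SO(4,3)$, and
$\mu_2\circ\ell$ is bounded on an infinite subset of $\Ga$.
\end{cor}

\begin{proof}
We may assume that $\Ga$ acts freely, and that the Zariski closure $G$ of $\ell(\Ga)$ is
Zariski connected. Then every element of $G$ has the eigenvalue $1$. Since $7$ is an odd prime,
$G$ is, up to scalars, a real form of $SL_7$, $SO_7$, $G_2$ or the irreducible $PGL_2$. The
eigenvalue condition excludes the scalars and $SL_7$. The group $\Ga$ is not virtually solvable,
so that (a) excludes the forms of real rank at most one. By \cite{AMS1} no properly
discontinuous group has Zariski dense linear part in $SO(5,2)$. The split group $G_2$ is
excluded by Proposition \ref{dense}. Only $SO(4,3)$ remains, and Corollary \ref{orth} applies.
\end{proof}

\begin{rem}\label{open}
The hypothesis on $\mu_{n-1}$ ensures that the space $U^\perp/U$ in Lemma \ref{sequence} has
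dimension at most three, so that Lemma \ref{plane} is available. A discrete subgroup of
$SO(4,3)$ may also contain sequences for which this space has signature $(3,2)$. Our proof does
not cover them. Neither does it cover reducible linear parts in dimension $7$ which are not
contained in $G_2$.
\end{rem}

\end{document}
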